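\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\var}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf A Schwarz Lemma for Maps into Hermitian and Hyperbolic Manifolds\thanks{2020 Mathematics Subject Classification 32Q45, 32F45, 53C55}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the Kobayashi pseudodistance of a compact K\"ahler manifold, and of many complete ones, in terms of the Riemannian distance and a lower bound on Ricci curvature. This yields a Schwarz lemma for maps into any hyperbolic manifold, in particular into hermitian manifolds of negative holomorphic sectional curvature.
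\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic map from a complete K\"ahler manifold $(M,g)$, with Ricci curvature $\ge -K$, to a hermitian manifold $(N,h)$. By Yau's Schwarz lemma \cite{Y}, $f^*h$ is bounded by a multiple of $Kg$ if the bisectional curvature of $h$ has a negative upper bound. Royden \cite{R} showed that a negative upper bound on the holomorphic sectional curvature is enough, provided $h$ is K\"ahler. It has been an open problem to find a Schwarz lemma under Royden's curvature assumptions when $h$ is not K\"ahler; see \cite{Br, YZ}. The difficulty is that the Bochner formula then contains a term that holomorphic sectional curvature does not control. We will prove such a lemma for all compact $M$ and for many noncompact ones. It turns out that the curvature of $h$ can be dispensed with altogether: Kobayashi hyperbolicity of $N$ suffices.

The underlying estimate involves no target at all. It says that the Kobayashi pseudodistance of $M$ has a modulus of continuity that depends only on $\dim M$ and $K$. This is our main result, Theorem 2.4, which we formulate in section 2. The following consequence is closest to the classical statements.

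\begin{theorem}
Let $(N,h)$ be a compact hermitian manifold that is Kobayashi hyperbolic, for example one of negative holomorphic sectional curvature. For each $n$ there is a constant $C=C(n,N,h)$ with the following property. Suppose $(M,g)$ is an $n$ dimensional K\"ahler manifold with $\Ric\ge -K$, $K\ge 0$, that is either compact, or complete and Stein, or complete with bounded curvature and positive injectivity radius. Then every holomorphic map $f:M\to N$ satisfies
\begin{equation}
f^*h\le CKg.
\end{equation}
\end{theorem}

Our results differ from those of Yau and Royden in two ways. First, for noncompact $M$ we impose a condition at infinity (Definition 2.1), and we do not know whether it can be dropped. Second, the constant in (1.1) depends on the target. We do obtain an estimate for all hermitian targets of holomorphic sectional curvature $\le-\kappa$ with constants that depend only on $n$ and $K/\kappa$ and on the scale $K^{-1/2}$, but at small distances it is of H\"older type (Corollary 2.5). Whether it can be improved to a Lipschitz estimate we leave open. An example at the end of the paper shows that the analogous improvement for the Kobayashi--Royden metric is false.

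Earlier extensions of Royden's theorem to hermitian targets assume more about $h$. Yang and Zheng \cite{YZ} require negative real bisectional curvature, and Broder and Stanfield \cite{BS} treat pluriclosed $h$. Another line of work bounds the holomorphic sectional curvature of the source instead of its Ricci curvature, see \cite{N}. For hyperbolic manifolds the closest result is the estimate behind OpenAI's proof of Kobayashi's ampleness conjecture \cite{O}: on a compact hyperbolic K\"ahler manifold the volume forms of all K\"ahler metrics with $\Ric\ge-1$ have a common positive lower bound. Zhang \cite{Z} developed this into a volume Schwarz lemma; see also \cite{I, LSWZ}. Theorem 1.1, with $f=\text{id}$, gives a common lower bound for the metrics themselves.

From \cite{O} we take the use of discs that are extremal for a functional involving area, the proof of their boundary regularity, and the formula that relates the second variation of area to Ricci curvature. These are reproved in section 2, in the generality we need. In \cite{O} the variations are estimated through a determinant, which controls volume only. To control each direction we use an operator norm, as Lempert does in comparing hermitian metrics \cite{L}. He estimates the operator norm of a homomorphism by testing it on a well chosen holomorphic section, and obtains a maximum principle. We compare $g$, along an extremal disc, with the flat metric that has the same boundary values, and estimate the operator norm of a covector in this flat metric. The test section is the derivative of the disc. A second extremal problem, with a boundary term of the kind used by Poletsky \cite{P}, then converts the resulting estimate for discs into one for Riemannian distance.

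\section{Invariant Metrics and Extremal Discs}

Let $(M,g)$ be a connected K\"ahler manifold of dimension $n\ge1$. For $v\in T^{1,0}M$ we write in local coordinates
$$
|v|^2=\sum g_{j\bar k}v_j\bar v_k,\qquad
\Ric(v)=-\sum\frac{\partial^2\log\det(g_{l\bar m})}{\partial z_j\partial\bar z_k}\,v_j\bar v_k,\qquad
\Delta=\sum g^{j\bar k}\frac{\partial^2}{\partial z_j\partial\bar z_k}.
$$
By $\Ric\ge-K$ we mean $\Ric(v)\ge-K|v|^2$ for all $v$. The real vector $v+\bar v$ is given length $|v|$, and $d_g$ is the resulting distance.

Let $D\subset\bC$ be the unit disc, with Poincar\'e metric $|dz|/(1-|z|^2)$. The Kobayashi pseudodistance $d_M$ is the largest pseudodistance on $M$ for which holomorphic maps $D\to M$ do not increase distance. It is locally Lipschitz with respect to $d_g$, holomorphic maps do not increase it, and $M$ is called hyperbolic if it is a distance. For $x\in M$ let $\mathcal L_x$ be the set of linear forms $\ell$ on $T_x^{1,0}M$ such that $|\ell\psi'(0)|\le1$ for all holomorphic $\psi:D\to M$ with $\psi(0)=x$. The Kobayashi--Busemann pseudometric is
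$$
B(v)=\sup\{|\ell v|:\ell\in\mathcal L_x\},\qquad v\in T^{1,0}_xM.
$$
Kobayashi proved that $B$ is upper semicontinuous and that $d_M$ is its integrated form \cite{K1}. In particular, for a $C^1$ path $\gamma:[0,1]\to M$
\begin{equation}
d_M(\gamma(0),\gamma(1))\le\int_0^1B(\gamma'(t))\,dt.
\end{equation}

We write $\la u\ra_r$ for the mean of a function $u$ over the circle $|z|=r$. Integrals over planar sets are with respect to Lebesgue measure. Green's formulas read
\begin{equation}
\frac1\pi\int_{|z|<r}u_{z\bar z}=\frac r2\la\partial_ru\ra_r,\qquad
\frac1\pi\int_{|z|<r}u_{z\bar z}\log\frac{r^2}{|z|^2}=\la u\ra_r-u(0).
\end{equation}
By a \emph{disc} centered at $x$ we will mean a holomorphic map $\varphi:D\to M$ with $\varphi(0)=x$, relatively compact image, and finite area $A(\varphi)$. Here
$$
A(\varphi)=\frac1\pi\int_D|\varphi'|^2,\qquad\text{and we also set}\qquad T(\varphi)=\frac1\pi\int_D|\varphi'|^2\log\frac1{|z|^2}.
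$$
The dilates $\varphi_r(z)=\varphi(rz)$, $0<r<1$, are again discs, and $T(\varphi_r)\le T(\varphi)<\infty$.

We need two standard facts about holomorphic maps with values in a compact set $Z\subset M$, see [MS, Lemma 4.3.1 and Theorem 4.1.2]. First, there are $\var_Z,C_Z>0$ such that
\begin{equation}
|\varphi'(z)|^2\le\frac{C_Z}{r^2}\int_{|w-z|<r}|\varphi'|^2\qquad\text{whenever the integral is less than }\var_Z.
\end{equation}
Second, an isolated singularity is removable if the area near it is finite.

\begin{definition}
We say that $(M,g)$ is tame if for every compact $Y\subset M$ and $a<\infty$ there is a compact $Y'\subset M$ with the following property. If a disc $\varphi$ is continuous on $\overline D$, $\varphi(\partial D)\subset Y$, and $A(\varphi)\le a$, then $\varphi(D)\subset Y'$.
\end{definition}

Compact manifolds are tame. By the maximum principle so are manifolds with a continuous plurisubharmonic exhaustion function, for example Stein manifolds. A complete manifold with bounded curvature and positive injectivity radius is also tame. Indeed, by the monotonicity formula there are $r,c>0$ such that a disc has area at least $c$ in any ball of radius $r$ that is centered on the disc and misses its boundary. Hence discs of bounded area stay within bounded distance of their boundaries.

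Suppose now that $b:M\to\bR$ is Lipschitz, with constant $L$. If $\varphi$ is a disc and $1/2\le r<r'<1$, then $\int_r^1\la|\varphi'|^2\ra_t\,dt\le A(\varphi)-A(\varphi_r)$, and so
\begin{equation}
|\la b\circ\varphi\ra_{r'}-\la b\circ\varphi\ra_r|\le L\int_r^{r'}\la|\varphi'|\ra_t\,dt\le L\sqrt{(1-r)\big(A(\varphi)-A(\varphi_r)\big)}.
\end{equation}
Thus $\la b\circ\varphi\ra_1=\lim_{r\to1}\la b\circ\varphi\ra_r$ exists. Assume in addition that $b$ is of class $C^2$ and that its sublevel sets are compact. Fix $x\in M$, $\ell\in\mathcal L_x$, $p\ge2$, and $\var>0$. For discs centered at $x$ define
$$
J(\varphi)=A(\varphi)+\var T(\varphi)+\la b\circ\varphi\ra_1-s(\varphi)^{2p},\qquad s(\varphi)=|\ell\varphi'(0)|\le1.
$$
On the constant disc $J$ takes the value $b(x)$. The term $\var T$ serves only to prevent bubbling at the center.

\begin{lemma}
If $(M,g)$ is complete and tame, then $J$ attains its minimum. A minimizer $\varphi$ extends continuously to $\overline D$, and for $1/2\le r<1$
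\begin{gather}
A(\varphi)-A(\varphi_r)\le2p(1-r)s(\varphi)^{2p}+L\sqrt{(1-r)\big(A(\varphi)-A(\varphi_r)\big)},\\
A(\varphi)-A(\varphi_r)\le(4p+L^2)(1-r).
\end{gather}
\end{lemma}

\begin{proof}
Fix a compact $Z\ni x$, and consider first discs with image in $Z$. Take a minimizing sequence $\varphi^k$ with $J(\varphi^k)\le b(x)$. Then
$$
A(\varphi^k)+\var T(\varphi^k)\le a:=b(x)-\min b+1.
$$
We can assume that the measures with density $|(\varphi^k)'|^2$ converge weakly on $D$. Let $S$ be the finite set where the limit has an atom of mass $\ge\var_Z$. As $A(\varphi^k_r)\le T(\varphi^k)/\log r^{-2}$, the origin is not in $S$. By (2.3) a subsequence converges locally uniformly on $D\setminus S$. The limit has finite area, hence extends to a disc $\varphi:D\to Z$, centered at $x$.

Along this subsequence $s(\varphi^k)\to s(\varphi)$, and $A,T$ are lower semicontinuous by Fatou's lemma. The means of $b\circ\varphi^k$ converge on circles that avoid $S$, and therefore by (2.4) on $\partial D$ as well. So $\varphi$ minimizes $J$ among discs in $Z$.

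For any such minimizer, $J(\varphi)\le J(\varphi_r)$ and (2.4) imply (2.5), and (2.5) implies (2.6). By (2.3) and (2.6), $|\varphi'(z)|=O((1-|z|)^{-1/2})$. Integrating along radii we see that $\varphi$ extends continuously to $\overline D$.

It remains to remove the restriction to $Z$. By (2.6) there are radii $r$ arbitrarily close to $1$ with $\la|\varphi'|^2\ra_r\le4p+L^2$. Hence $\varphi(\partial D)$ has diameter at most $2\pi\sqrt{4p+L^2}$. Since $J(\varphi)\le b(x)$, it meets the compact set $\{b\le b(x)+1\}$. By completeness $\varphi(\partial D)$ lies in a compact set $Y$ independent of $Z$. As $A(\varphi)\le a$, tameness confines $\varphi$ to a compact set $Y'$, also independent of $Z$. It follows that a minimizer for $Z=Y'$ minimizes $J$ among all discs centered at $x$.
\end{proof}

The next lemma involves a second metric along a minimizer. We will construct a holomorphic frame $X_1,\dots,X_n$ of $\varphi^*T^{1,0}M$, continuous on $\overline D$ and orthonormal for $g$ on $\partial D$. Declaring it orthonormal on all of $\overline D$ defines a flat hermitian metric $|\ |_0$. We denote by $\|\ell\|_0$ the operator norm of $\ell$ with respect to this metric at $z=0$, so that $\|\ell\|_0^2=\sum|\ell X_j(0)|^2$.

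\begin{lemma}
If $\varphi$ is a minimizer as in Lemma 2.2 and $s=s(\varphi)$, then such a frame exists, and
\begin{align}
|\varphi'(0)|_0^2&\le ps^{2p}+L\sqrt{4p+L^2},\\
p^2s^{2p-2}\|\ell\|_0^2&\le n(1+\var)-\frac1\pi\int_D\Ric(\varphi')+\la(\Delta b)\circ\varphi\ra_1.
\end{align}
\end{lemma}

\begin{proof}
By [F, Theorem 1.2], the graph of a continuous map $\overline D\to M$ that is holomorphic on $D$ has a neighborhood in $\bC\times M$ which is biholomorphic, over $\bC$, to an open subset of a holomorphic vector bundle over a neighborhood of $\overline D$. The bundle can be taken trivial. Thus we can write
$$
\varphi(z)=\chi(z,F(z)),\qquad z\in\overline D,
$$
where $F:\overline D\to\bC^n$ is continuous and holomorphic on $D$, and $\chi(z,w)\in M$ is holomorphic near the graph of $F$, with $\chi_w=\partial\chi/\partial w$ invertible. Since $\varphi'=\chi_z+\chi_wF'$, (2.6) shows that the integral of $|F'|^2$ over $r<|z|<1$ is $O(1-r)$. But $\la|F'|^2\ra_r$ increases with $r$, so $F'$ is in the Hardy space $H^2$.

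Let $G(z)$ be the Gram matrix of the columns of $\chi_w(z,F(z))$. It is positive definite, and a smooth function of $z$ and $F(z)$. If a subscript $\tau$ denotes rotation of the variable by the angle $\tau$, then $\|G_\tau-G\|=O(|\tau|)$ in $L^2(\partial D)$. By the Wiener--Masani theorem \cite{WM} there is a holomorphic matrix function $Q$ on $D$, with $Q$ and $Q^{-1}$ bounded, such that $Q^*GQ=I$ almost everywhere on $\partial D$. Then $GQ=(Q^{-1})^*$ has no Fourier coefficients of positive index, and so $G_\tau Q_\tau-GQ$ is orthogonal to $H^2$. Pairing it with $Q_\tau-Q$ gives
$$
\big(G(Q_\tau-Q),Q_\tau-Q\big)_{L^2}=\big((G-G_\tau)Q_\tau,Q_\tau-Q\big)_{L^2}.
$$
Hence $\|Q_\tau-Q\|=O(|\tau|)$, which means that $Q'\in H^2$. In particular $Q$ is continuous and invertible on $\overline D$. With $q_j$ the columns of $Q$, the sections $X_j=\chi_wq_j$ form the required frame. Their Gram matrix $P=Q^*GQ$ tends to $I$ uniformly as $|z|\to1$, and $\la|\partial_rP|\ra_r$ stays bounded.

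To prove (2.7) we apply the maximum principle to the section $\varphi'$. As $|\ |_0$ is flat, $\log|\varphi'|_0$ is subharmonic. (This is the simplest case of [L, Theorem 1.1]; directly, $|\varphi'|_0^2=\sum|c_j|^2$ if $\varphi'=\sum c_jX_j$.) Therefore $\la|\varphi'|_0^2\ra_r$ increases to a limit $E\ge|\varphi'(0)|_0^2$. Since $P\to I$, also $\la|\varphi'|^2\ra_r\to E$, whence
$$
\frac{A(\varphi)-A(\varphi_r)}{1-r}\to2E\qquad\text{as }r\to1.
$$
Now (2.5) and (2.6) give $2E\le2ps^{2p}+L\sqrt{2E}$ and $2E\le4p+L^2$, and (2.7) follows.

To prove (2.8) consider, for small $\zeta\in\bC$, the discs
$$
\Phi_j(z,\zeta)=\chi\big(z,F(z)+\zeta zq_j(z)\big),\qquad j=1,\dots,n.
$$
They are centered at $x$, their derivative at the center is $\varphi'(0)+\zeta X_j(0)$, and $\partial_\zeta\Phi_j(z,0)=zX_j(z)$. The function $|\partial_z\Phi_j|^2$ and its first two $\zeta$ derivatives are dominated by a multiple of $1+|F'|^2+|Q'|^2$. Hence $J(\Phi_j(\cdot,\zeta))$ is of class $C^2$ in $\zeta$, and we may differentiate under the integral sign. Because $g$ has local potentials,
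$$
\partial_\zeta\partial_{\bar\zeta}|\partial_z\Phi_j|^2=\partial_z\partial_{\bar z}|\partial_\zeta\Phi_j|^2.
$$

We apply $\sum_j\partial_\zeta\partial_{\bar\zeta}$ at $\zeta=0$ to each of the four terms of $J$. By (2.2) the area contributes
$$
\lim_{r\to1}\frac1\pi\int_{|z|<r}(|z|^2\tr P)_{z\bar z}=n+\lim_{r\to1}\frac12\la\tr\partial_rP\ra_r.
$$
On the other hand $(\log\det P)_{z\bar z}=-\Ric(\varphi')$, so that
$$
-\frac1\pi\int_D\Ric(\varphi')=\lim_{r\to1}\frac12\la\tr P^{-1}\partial_rP\ra_r=\lim_{r\to1}\frac12\la\tr\partial_rP\ra_r.
$$
The area thus contributes $n-\pi^{-1}\int_D\Ric(\varphi')$. By the second formula in (2.2), $\var T$ contributes $\var\la\tr P\ra_1=\var n$. The boundary term contributes $\la(\Delta b)\circ\varphi\ra_1$, since the vectors $zX_j$ are orthonormal on $\partial D$. The last term contributes $-p^2s^{2p-2}\sum|\ell X_j(0)|^2$. At a minimum the total is nonnegative, and this is (2.8).
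\end{proof}

Here is the main result.

\begin{theorem}
For each $n$ there is a constant $C_n$ such that the following holds. Let $(M,g)$ be a complete and tame K\"ahler manifold of dimension $n$, with $\Ric\ge-K$, $K\ge0$. If $x,y\in M$ and $\delta=\sqrt K\,d_g(x,y)$, then
$$
d_M(x,y)\le C_n\max\big(\delta,\ \delta^{1/(n+1)}\big).
$$
\end{theorem}

For instance, on any bounded pseudoconvex domain in $\bC^n$ the Kobayashi distance is at most $C_n(1+d_g)$, where $g$ is the complete K\"ahler--Einstein metric with $\Ric=-1$. We do not claim that the exponent $1/(n+1)$ is optimal. For maps the theorem implies the following, of which Theorem 1.1 is a special case.

\begin{corollary}
Let $(M,g)$ be as in Theorem 2.4, $(N,h)$ a connected hermitian manifold, and $f:M\to N$ holomorphic.

{\rm(a)} If $N$ is hyperbolic and $Y\subset N$ is compact, then $f^*h\le CKg$ on $f^{-1}(Y)$, where $C$ depends only on $n$, $N$, $h$, and $Y$.

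{\rm(b)} If the holomorphic sectional curvature of $h$ is $\le-\kappa<0$, then $N$ is hyperbolic, and with $\delta=\sqrt K\,d_g(x,y)$
$$
d_h(f(x),f(y))\le2C_n\kappa^{-1/2}\max\big(\delta,\ \delta^{1/(n+1)}\big),\qquad x,y\in M.
$$
\end{corollary}

\begin{proof}
In (b) curvature is normalized so that holomorphic curves in $N$ have Gaussian curvature $\le-\kappa$. Ahlfors's lemma \cite{A} then gives $d_h\le2\kappa^{-1/2}d_N$. Since $d_N(f(x),f(y))\le d_M(x,y)$, (b) follows from the theorem.

In (a) we can assume $K=1$, by rescaling $g$ if $K>0$ and by passing to a limit if $K=0$. Cover $Y$ by finitely many coordinate balls, each relatively compact in its chart. The distance $d_N$ induces the topology of $N$ \cite{Ba}. Hence there is an $\eta>0$ such that any $d_N$ ball of radius $\eta$ centered in $Y$ lies in one of these coordinate balls. By the theorem there is an $r\in(0,1]$, depending only on $n$ and $\eta$, such that if $f(x)\in Y$, then $f$ maps the $d_g$ ball of radius $r$ about $x$ into one of them. The components of $f$ on this ball are uniformly bounded and holomorphic, hence harmonic. The gradient estimate of Cheng and Yau \cite{CY1} bounds their derivatives at $x$ by a constant of the required type.
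\end{proof}

\section{The proof of Theorem 2.4}

If $K>0$, replacing $g$ by $Kg$ reduces the theorem to the case $K=1$. The case $K=0$ then follows by letting $K\to0$. So let $\Ric\ge-1$, and put $\beta=1/(2n+2)$. Constants denoted by $C$ will depend only on $n$. Those denoted by $C'$ may depend on all data except the parameter $\var\in(0,1)$. Since $g$ is complete and its Ricci curvature is bounded below, there is a smooth function $\rho\ge0$ on $M$ with compact sublevel sets, such that $|\nabla\rho|$ and $\Delta\rho$ are bounded [SY, Chapter I, Theorem 4.2]. If $M$ is compact we take $\rho=0$.

We first show that every disc $\psi$ satisfies
\begin{equation}
B(\psi'(0))\le A(\psi)^\beta.
\end{equation}
Let $x=\psi(0)$, $\ell\in\mathcal L_x$, $p>n+1$, and $b=\var\rho$. Let $\varphi$ minimize the corresponding functional $J$, and write $s=s(\varphi)$. From $J(\varphi)\le b(x)$ we obtain $A(\varphi)\le1+C'\var$. Also $L\le C'\var$ and $\Delta b\le C'\var$. Since $-\pi^{-1}\int_D\Ric(\varphi')\le A(\varphi)$, Lemma 2.3 gives
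$$
|\varphi'(0)|_0^2\le ps^{2p}+C'\var,\qquad p^2s^{2p-2}\|\ell\|_0^2\le n+1+C'\var.
$$
Testing the operator norm on $\varphi'(0)$, we have $s\le\|\ell\|_0\,|\varphi'(0)|_0$. Therefore
$$
p^2s^{2p}\le(n+1+C'\var)(ps^{2p}+C'\var).
$$
As $p>n+1$ and $s\le1$, this forces $s^{2p}\le C'\var$. Consequently $J(\psi)\ge J(\varphi)\ge-C'\var$. Letting $\var\to0$ we find $|\ell\psi'(0)|^{2p}\le A(\psi)$. Now let $p\to n+1$ and take the supremum over $\ell$ to obtain (3.1).

Next we claim that if a disc $\varphi$ is continuous on $\overline D$, then
\begin{equation}
\la d_M(\varphi(0),\varphi)\ra_1\le CA(\varphi)^\beta.
\end{equation}
For $z\in D$ let $a(z)$ be the integral of $|\varphi'|^2/\pi$ over the set $\{w:|w-z|<(1-|z|)/2\}$. Applying (3.1) to $\psi(w)=\varphi(z+(1-|z|)w/2)$ gives
$$
B(\varphi'(z))\le\frac{2a(z)^\beta}{1-|z|}.
$$
For fixed $w$, the angles $\theta$ with $|w-re^{i\theta}|<(1-r)/2$ form a set of measure at most $C(1-r)$. By Fubini's theorem $\la a\ra_r\le C(1-r)A(\varphi)$. We use (2.1) along the radii, the continuity of $d_M$, and the concavity of $t\mapsto t^\beta$ to conclude
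$$
\la d_M(\varphi(0),\varphi)\ra_1\le\int_0^1\frac{2\la a\ra_r^\beta}{1-r}\,dr\le CA(\varphi)^\beta\int_0^1(1-r)^{\beta-1}dr.
$$
This proves (3.2).

To pass from discs to Riemannian distance we use the resolvents
$$
R_t=\int_0^\infty e^{-\sigma}e^{\sigma t\Delta}\,d\sigma,\qquad0<t\le1/2,
$$
acting on bounded continuous functions. Here $e^{\sigma\Delta}$ is the heat semigroup. We write $\|\ \|_\infty$ for the supremum norm. The function $R_tv$ is bounded by $\|v\|_\infty$ and solves $(1-t\Delta)R_tv=v$. It is of class $C^2$ if $v$ is locally Lipschitz. The lower Ricci bound implies $|\nabla e^{\sigma\Delta}v|\le C(1+\sigma^{-1/2})\|v\|_\infty$, see [BGL, Theorem 4.7.2]. Hence
\begin{equation}
|\nabla R_tv|\le Ct^{-1/2}\|v\|_\infty.
\end{equation}

Fix $y\in M$ and let $u=\min(d_M(y,\cdot),1)$. We will show that
\begin{equation}
\|R_tu-u\|_\infty\le Ct^\beta.
\end{equation}
Put $w=R_tu$ and $\lambda=t^{\beta-1}$. Given $x\in M$, let $\varphi$ minimize $J$ with $\ell=0$, $p=2$, and
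$$
b=\var\rho-w/\lambda.
$$
This $b$ is of class $C^2$, it is Lipschitz by (3.3), and its sublevel sets are compact. Write $A=A(\varphi)$. The inequalities $J(\varphi)\le b(x)$ and (2.8) give, respectively,
$$
w(x)\le\la w\circ\varphi\ra_1-\lambda A+C'\var,\qquad
\la(\Delta w)\circ\varphi\ra_1\le\lambda(n+A)+C'\var.
$$
Since $u$ is $1$--Lipschitz for $d_M$, (3.2) gives $\la u\circ\varphi\ra_1\le u(x)+CA^\beta$. We combine these three estimates with $w=u+t\Delta w$:
$$
w(x)-u(x)\le CA^\beta-(1-t)\lambda A+n\lambda t+C'\var.
$$
Here $\lambda t=t^\beta$, and by Young's inequality $CA^\beta-\lambda A/2$ is at most a dimensional constant times $t^\beta$, whatever $A$ is. Letting $\var\to0$ we obtain $w(x)-u(x)\le Ct^\beta$. The same argument applies to $-u$, and (3.4) follows.

Let $t_k=2^{-k}$, $k\ge1$. The resolvent identity says
$$
R_{t_{k+1}}u-R_{t_k}u=\tfrac12R_{t_{k+1}}(u-R_{t_k}u).
$$
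By (3.3) and (3.4) the gradient of this function is bounded by $Ct_k^{\beta-1/2}$. Also $|\nabla R_{t_1}u|\le C$. As $\beta<1/2$, summation gives $|\nabla R_{t_k}u|\le Ct_k^{\beta-1/2}$. If $\delta=d_g(x,y)\in(0,1/2]$, choose $k$ with $t_k\le\delta^2<2t_k$. Then
$$
\min(d_M(x,y),1)=u(x)-u(y)\le Ct_k^\beta+Ct_k^{\beta-1/2}\delta\le C\delta^{2\beta}.
$$
There is a $\delta_0>0$, depending only on $n$, such that the right hand side is less than $1$ for $\delta\le\delta_0$. For such $\delta$ we have proved $d_M(x,y)\le C\delta^{1/(n+1)}$. If $\delta>\delta_0$, we cut a minimal geodesic from $x$ to $y$ into at most $2\delta/\delta_0$ pieces of length $\le\delta_0$, and obtain $d_M(x,y)\le2\delta/\delta_0$. This completes the proof.

One might hope to derive Theorem 2.4 from a bound on the Kobayashi--Royden pseudometric
$$
k_M(v)=\inf\{1/\sigma:\ \sigma>0,\ \psi'(0)=\sigma v\text{ for some holomorphic }\psi:D\to M\}.
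$$
However, when $n\ge3$ there is no constant $C$ such that $k_M(v)\le C|v|$ on all the manifolds of Theorem 2.4 with $K=1$. To see this, let $0<\eta<1/4$ and
$$
M=\{z\in\bC^{n+1}:\ z_0^2+\dots+z_n^2=\eta^2,\ |z|<1\}.
$$
This is a strongly pseudoconvex domain in an affine quadric. It is Stein, and by \cite{CY2} it has a unique complete K\"ahler metric $g$ with $\Ric(v)=-|v|^2$. The metric is invariant under the real orthogonal group. The stabilizer of $x=(\eta,0,\dots,0)$ acts irreducibly on $T^{1,0}_xM$, so at $x$ we have $g=\mu\sum_1^n|dz_j|^2$ with some $\mu>0$.

The form $\Omega=dz_1\wedge\dots\wedge dz_n/z_0$ extends to a nowhere vanishing holomorphic form on $M$, and $\Psi=\log(\det g/|\Omega|^2)$ is plurisubharmonic by the Einstein equation. Points of $M$ with $|z|=1/2$ are centers of coordinate balls of fixed radius, on which the coefficient of $\Omega$ is bounded away from $0$ uniformly in $\eta$. The Schwarz lemma for volume forms \cite{K2}, applied to these balls, gives $\Psi\le C$ where $|z|=1/2$. By the maximum principle $\Psi(x)\le C$, that is, $\mu^n\eta^2\le C$.

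On the other hand, let $v=\partial/\partial z_1\in T^{1,0}_xM$, and suppose $\psi=(\psi_0,\dots,\psi_n):D\to M$ satisfies $\psi(0)=x$, $\psi'(0)=\sigma v$. Differentiating the equation of $M$ twice gives $\eta\psi_0''(0)+\sigma^2=0$. Cauchy's estimate then yields $\sigma^2\le2\eta$. Hence
$$
\frac{k_M(v)^2}{|v|^2}\ge\frac1{2\eta\mu}\ge\frac{\eta^{2/n-1}}{C},
$$
which tends to infinity as $\eta\to0$.

\end{document}
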